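\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmrk}[thrm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\lien}{\mathfrak n}
\newcommand{\lieg}{\mathfrak g}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[Heat kernels in homogeneous negative curvature]{Sharp heat kernel bounds on homogeneous manifolds of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two-sided estimates, valid for all times and all pairs of points, for the heat kernel of every homogeneous Riemannian manifold of negative curvature. They have the form found by Davies and Mandouvalos in hyperbolic space and by Anker, Damek and Yacoub in Damek--Ricci spaces, although in general the kernel is not radial and spherical analysis is not available. When $t\ge1$ and the distance is at most a multiple of $t$, we obtain the same estimates for every left-invariant subRiemannian structure on a Heintze group.
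\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{Heintze group} is a semidirect product $G=N\rtimes\R$, where $N$ is a nontrivial, simply connected nilpotent Lie group and $\R$ acts through a derivation $D$ whose eigenvalues have positive real part. By theorems of Kobayashi \cite{Ko} and Heintze \cite{Hei}, every connected homogeneous Riemannian manifold of negative sectional curvature is isometric to a Heintze group with a left-invariant metric. The cosets of $N$ are then horospheres of constant mean curvature $Q>0$. With the normalization of Section \ref{s:groups} one has $Q=\tr D$.

Let $n=\dim G$, let $d$ be the distance, and let $\Gamma_t(x,y)$ be the kernel of the heat semigroup $e^{t\Delta}$. We are interested in comparing $\Gamma_t(x,y)$ with the value at $d=d(x,y)$ of
\begin{equation}\label{model}
\Phi(t,d)=t^{-\frac n2}(1+d)(1+d+t)^{\frac{n-3}2}
\exp\Big(-\frac{Q^2t}4-\frac{Qd}2-\frac{d^2}{4t}\Big).
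\end{equation}
We write $f\asymp g$ if $f/g$ lies between two positive constants. The global estimate $\Gamma\asymp\Phi$ is known in the following settings.
\begin{itemize}
\item (Real hyperbolic space) Here $Q=n-1$, and the result is due to Davies and Mandouvalos \cite{DM}.
\item (Damek--Ricci spaces) This class contains the other noncompact symmetric spaces of rank one. The result is due to Anker, Damek and Yacoub \cite{ADY}; see \cite{BS} for derivatives, and \cite{AJ}, \cite{AO} for the analogue in symmetric spaces of higher rank.
\item (Asymptotically hyperbolic Cartan--Hadamard manifolds) Chen and Hassell \cite{CH} proved the estimate, with $Q=n-1$, when there is no eigenvalue and no resonance at the bottom of the spectrum.
\end{itemize}
The first two results rest on explicit formulas for a radial kernel. A manifold with a radial heat kernel is harmonic, and by Heber's classification \cite{Heb} there are no further harmonic manifolds among the Heintze groups. The third result requires the curvature to tend to a constant at infinity, which excludes all homogeneous examples except hyperbolic space.

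Much less is known on a general Heintze group. The on-diagonal decay $t^{-3/2}e^{-Q^2t/4}$, and Gaussian upper bounds with non-sharp exponents, belong to the theory developed by Bougerol \cite{Bou}, Varopoulos \cite{Va} and Mustapha \cite{Mu}; see also Penney and Urban \cite{PU}. Pointwise bounds for Poisson kernels and Green functions were obtained by Damek \cite{Da}, by Damek, Hulanicki and Urban \cite{DHU} and by Urban \cite{Ur}. In another direction, Ledrappier and Lim \cite{LL} found the large time asymptotics, for fixed $x$ and $y$, on universal covers of closed negatively curved manifolds. To our knowledge, matching global bounds for the heat kernel were not known on any non-harmonic homogeneous manifold of negative curvature.

\medskip

{\it The purpose of this paper is to show that $\Gamma\asymp\Phi$ on all of these manifolds. Up to constants, the heat kernel depends only on the time, the distance, the dimension and the single number $Q$.}

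\medskip

A simple example shows what is involved. For $\lambda>1$ consider $\R^3$ with the metric
$$ds^2+e^{-2s}dz_1^2+e^{-2\lambda s}dz_2^2 .$$
Its curvature ranges between $-\lambda^2$ and $-1$, and $Q=1+\lambda$. The comparison theorems \cite{CY}, \cite{DGM} place $\Gamma$ between the expressions \eqref{model} with $Q=2\lambda$ and with $Q=2$, so they leave a gap which is exponential both in $t$ and in $d$. The metrics induced on the planes $\{s=\text{const}\}$ degenerate at different rates in different directions, and geodesic spheres do not have constant mean curvature. Nevertheless we will see that
$$\Gamma_t(x,y)\asymp t^{-3/2}(1+d)\,e^{-(1+\lambda)^2t/4-(1+\lambda)d/2-d^2/4t}.$$

Our main result is the following.

\begin{thrm}\label{main}
Let $G$ be a Heintze group with a left-invariant Riemannian metric of nonpositive sectional curvature. There exists $C>0$ such that for all $t>0$ and $x,y\in G$,
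$$C^{-1}\,\Phi(t,d(x,y))\le\Gamma_t(x,y)\le C\,\Phi(t,d(x,y)).$$
In particular this holds on every connected homogeneous Riemannian manifold of negative curvature.
\end{thrm}

Damek--Ricci spaces have nonpositive curvature \cite{BTV}, so they are included. As long as the \emph{speed} $d/t$ stays bounded we need neither a curvature hypothesis nor ellipticity.

\begin{thrm}\label{bounded}
Let $G$ be a Heintze group with a left-invariant Riemannian or subRiemannian structure. Let $d$ be its Carnot--Carath\'eodory distance and $\Gamma$ the heat kernel of the subLaplacian \eqref{laplacian}. For every $\Lambda\ge1$, and with constants depending on $\Lambda$, one has
$$\Gamma_t(x,y)\asymp t^{-3/2}(1+d)\exp\Big(-\frac{Q^2t}4-\frac{Qd}2-\frac{d^2}{4t}\Big)$$
whenever $t\ge1$ and $d=d(x,y)\le\Lambda t$.
\end{thrm}

In the special case of the standard subLaplacian on the extension of a stratified group by its dilations, there is an exact formula for $\Gamma$ in terms of the heat kernel of $N$; see \cite{MOV} and the references there. No formula of that kind is used here.

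The proof of Theorem \ref{bounded} starts from the decomposition of the diffusion into a one-dimensional Brownian motion and an evolution on $N$, which is the basic tool in \cite{Va}, \cite{Mu} and \cite{DHU}. We bound the displacement in $N$ uniformly over all first passage times and all starting heights, and then classify paths by their maximal height.

For large speeds a different argument is needed. The mean curvature of the spheres centered at a point is close to $Q$ except near one geodesic ray, and we use this to build barriers outside a tube of width $\sqrt{t/d}$ around that ray. Inside the tube we follow the kernel with a one-parameter group of isometries. After rescaling, this removes the speed from the equation and gives a Harnack inequality with a uniform constant. The size of the kernel in the tube is then determined by its integral over horospheres, which is known exactly.

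In the last two sections we deduce Green function estimates that are uniform in the spectral parameter, and a Sobolev inequality at the bottom of the spectrum.

\section{Definitions and preliminary results}

The letters $c,C$ denote positive constants that may change from line to line. They depend only on the group, on its metric structure and on the parameters indicated.

\subsection{Heintze groups}\label{s:groups}
Let $\lieg$ and $\lien$ be the Lie algebras of $G$ and $N$. A left-invariant subRiemannian structure is given by a subspace of $\lieg$ that generates $\lieg$, together with an inner product on it. In the Riemannian case the subspace is $\lieg$ itself. Choose an orthonormal basis $X_0,\dots,X_k$ of this subspace with $X_1,\dots,X_k\in\lien$; then $X_0\notin\lien$. Since $\lien$ is nilpotent, the eigenvalues of $\ad X|_\lien$ depend only on the class of $X$ modulo $\lien$. Hence we can choose the sign of $X_0$ so that the eigenvalues of $D=\ad X_0|_\lien$ have positive real part. We set
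$$Q=\tr D,\qquad a_s=\exp(sX_0),\qquad \delta_s(z)=a_sza_{-s}\quad(z\in N).$$
Each $x\in G$ is uniquely of the form $x=za_s$, and we call $h(x)=s$ its \emph{height}. In these coordinates $X_0=\p_s$, while for $i\ge1$ the field $X_i$ acts in the variable $z$ as the left-invariant field $e^{sD}X_i$ of $N$.

Extend the inner product to $\lieg$ so that $X_0\perp\lien$. Denote by $dz$ the resulting Riemannian volume of $N$, and by $|z|$ the Riemannian distance in $N$ between $z$ and the identity. There exists $\alpha>0$ such that for $s\ge0$
\begin{equation}\label{contract}
\|e^{-sD}\|\le Ce^{-\alpha s},\qquad |\delta_{-s}z|\le Ce^{-\alpha s}|z|,\qquad |\delta_sz|\le e^{Cs}|z|.
\end{equation}
The measures $d\mu=e^{-Qs}dz\,ds$ and $d\mu_r=dz\,ds$ are a left and a right Haar measure of $G$. The subLaplacian associated with $\mu$ is
\begin{equation}\label{laplacian}
\Delta=\sum_{i=0}^kX_i^2-QX_0,
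\end{equation}
and $\Gamma$ is its heat kernel with respect to $\mu$. In the Riemannian case $\Delta$ is the Laplace--Beltrami operator.

\subsection{The distances on the horospheres}
For $\ell\in\R$, $x=za_s$ and $y=z'a_{s'}$ we define
$$d_\ell(x,y)=|\delta_{-\ell}(z^{-1}z')|.$$
This is the distance, inside $\{h=\ell\}$, between the vertical projections $za_\ell$ and $z'a_\ell$. It satisfies the triangle inequality, and $d_{\ell+h(g)}(gx,gy)=d_\ell(x,y)$ for $g\in G$. We also set
$$m=m(x,y)=\tfrac12\big(d(x,y)+h(x)+h(y)\big)\ge\max(h(x),h(y)).$$
The next lemma is a form of the familiar fact that a geodesic first rises to about the height $m$ and then descends; compare \cite{LPX}.

\begin{lemma}\label{top}
For all $x,y\in G$ one has $d_m(x,y)\le C$. Moreover
$$1+d_\ell(x,y)\ge c\,e^{\alpha(m-\ell)}\qquad\text{for all }\ell\ge\max(h(x),h(y)).$$
\end{lemma}

\begin{proof}
Let $\gamma:[0,d]\to G$ be a unit speed minimizing curve from $x$ to $y$. Since $h$ is $1$-Lipschitz,
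$$h(\gamma(u))\le\min\big(h(x)+u,\,h(y)+d-u\big)=m-|u-u_*|,\qquad u_*=m-h(x).$$
By \eqref{contract} the projection of $\gamma$ to $\{h=m\}$ has length at most $C\int_\R e^{-\alpha|u-u_*|}du$. This proves the first claim.

Let $\ell_0$ be the smallest $\ell'\ge\ell$ with $d_{\ell'}(x,y)\le1$. Joining $x$ and $y$ vertically to the level $\ell_0$ gives $d(x,y)\le2\ell_0-h(x)-h(y)+C$, so $m\le\ell_0+C$. If $\ell_0=\ell$ we are done. Otherwise $1=d_{\ell_0}(x,y)\le Ce^{-\alpha(\ell_0-\ell)}d_\ell(x,y)$.
\end{proof}

\subsection{The diffusion}
The operator $L=\sum_{i=0}^kX_i^2$ is symmetric with respect to $\mu_r$, and $\Delta+Q^2/4=e^{Qh/2}Le^{-Qh/2}$. Its heat kernel $q$ with respect to $\mu_r$ is smooth, positive and symmetric, and
\begin{equation}\label{conjugate}
\begin{gathered}
\Gamma_t(x,y)=e^{-Q^2t/4+Q(h(x)+h(y))/2}\,q_t(x,y),\\
q_t(gx,gy)=e^{-Qh(g)}q_t(x,y).
\end{gathered}
\end{equation}
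We will use the local Harnack inequality of Bony \cite{Bony}, \cite[Chapter III]{VSC}. If $O\subset G$ is open and connected and $K\subset O$ is compact, then every nonnegative solution of $\p_tu=Lu$ in $(\tau-1,\infty)\times xO$ satisfies
\begin{equation}\label{bony}
\sup_{xK}u(\tau,\cdot)\le C_{K,O}\inf_{xK}u(\tau+1,\cdot).
\end{equation}
By invariance, the constant does not depend on $x\in G$ or on $\tau$.

Let $Z_t=z_ta_{\sigma_t}$ be the diffusion generated by $L$. Then $\sigma$ is a Brownian motion with generator $\p_s^2$. Conditionally on $\sigma$, the process $z_t$ is the diffusion on $N$ with the time dependent generator $\sum_{i\ge1}(e^{\sigma_tD}X_i)^2$. Let $T_\ell$ be the first time at which $\sigma=\ell$. If $\lambda=\ell-h(x)>0$, then under $\Pb_x$ this time has density
$$\varphi_t(\lambda)=(4\pi)^{-1/2}\lambda\,t^{-3/2}e^{-\lambda^2/4t}.$$
The Laplace transform of this density at $\kappa^2$ is $e^{-\kappa\lambda}$. In particular $\varphi(\lambda)*\varphi(\lambda')=\varphi(\lambda+\lambda')$.

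Let $q^\ell$ be the kernel of the process killed at $T_\ell$, set equal to zero if one of the two points has height at least $\ell$. It is symmetric and increases to $q^\infty=q$ as $\ell\to\infty$. For $h(x)\le\ell<\ell'\le\infty$ and $h(y)<\ell$, the Dynkin--Hunt formula reads
\begin{equation}\label{hunt}
q^{\ell'}_t(x,y)=q^\ell_t(x,y)+\E_x\big[q^{\ell'}_{t-T_\ell}(Z_{T_\ell},y);\,T_\ell<t\big].
\end{equation}

\section{Uniform estimates for the horizontal displacement}

In this section we show that the diffusion reaches a higher level near the vertical projection of its starting point. The estimate is uniform in the distance traveled and in the time taken.

\begin{prop}\label{moment}
There exist $\theta,C>0$ such that, whenever $h(x)\le\ell$,
$$\E_x\big[e^{\theta d_\ell(x,Z_{T_\ell})}\,\big|\,T_\ell\big]\le C.$$
\end{prop}

\begin{proof}
By left invariance we may assume that $\ell=0$ and $x=a_{-s}$ with $s>0$. Then $d_0(x,Z_t)=|z_t|$. Write $T=T_0$. Let $\psi(z)=\int_N|zw|\chi(w)dw$, where $\chi$ is a smooth probability density with compact support. The function $\psi-|\cdot|$ is bounded, and so are the first and second left-invariant derivatives of $\psi$. By \eqref{contract}, for $\sigma\le0$ and $0<\theta\le1$,
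$$\sum_{i\ge1}(e^{\sigma D}X_i)^2e^{\theta\psi}\le C_0\theta\,e^{2\alpha\sigma}e^{\theta\psi}.$$
It\^o's formula, applied conditionally on $\sigma$, gives
$$\E_x\big[e^{\theta|z_T|}\,\big|\,\sigma\big]\le Ce^{C_0\theta I},\qquad I=\int_0^Te^{2\alpha\sigma_u}du.$$

Given $T=\tau$, the process $u\mapsto-\sigma_{\tau-u}$ is a three-dimensional Bessel bridge. This is a classical consequence of Williams' time reversal theorem; see \cite[Chapters VII and XI]{RY}. It therefore has the law of $|\beta_u|$, where $\beta$ is a Brownian bridge in $\R^3$ of duration $\tau$ from $0$ to a point of norm $s$.

For a bridge with arbitrary endpoints and duration $\tau$, the vector $\beta_u$ is Gaussian. Its coordinates are independent, with variance $2u(\tau-u)/\tau\ge\min(u,\tau-u)$. Consequently
$$\E\int_0^\tau e^{-2\alpha|\beta_u|}du\le C\int_0^\infty\min(1,u^{-3/2})\,du=C_1.$$
Given its past, the remainder of a bridge is again a bridge. We can thus iterate this bound, as in Khasminskii's lemma, and obtain $\E_x[I^j\,|\,T]\le j!\,C_1^j$ for all $j$. It suffices to take $\theta$ with $C_0C_1\theta\le1/2$.
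\end{proof}

The Harnack inequality turns this into a pointwise bound.

\begin{lemma}\label{killed}
After decreasing $\theta$, for all $\tau>0$ and all $x,y$ with $h(x)=\ell$ and $h(y)\le\ell-1$ one has
$$q^{\ell+1}_\tau(y,x)\le Ce^{-Q\ell}e^{-\theta d_\ell(x,y)}\,\Pb_y\big(\tau+1<T_{\ell+1}\le\tau+2\big).$$
\end{lemma}

\begin{proof}
Let $O=\{|h|<1/2\}$, $K=\{za_s:|z|\le1,\ |s|\le1/4\}$ and $T=T_{\ell+1}$. The slab $xO$ does not contain $y$. Hence $q^{\ell+1}_t(y,\cdot)$, extended by zero to $t\le0$, solves $\p_tu=Lu$ in $\R\times xO$. From \eqref{bony} and $\mu_r(xK)=e^{Q\ell}\mu_r(K)$ we get
$$e^{Q\ell}q^{\ell+1}_\tau(y,x)\le C\,\Pb_y\big(Z_{\tau+1}\in xK,\ T>\tau+1\big).$$
Starting from any point of $xK$, the event $T\le1$ has probability at least $c$. By Proposition \ref{moment} the same is true of the event $\{T\le1,\ d_\ell(x,Z_T)\le R\}$, for a suitable constant $R$. Since $d_\ell\le Cd_{\ell+1}$, the Markov property yields
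$$e^{Q\ell}q^{\ell+1}_\tau(y,x)\le C\,\Pb_y\Big(\tau+1<T\le\tau+2,\ \ Cd_{\ell+1}(y,Z_T)\ge d_\ell(x,y)-R\Big).$$
We conclude by Proposition \ref{moment} and Chebyshev's inequality, conditionally on $T$.
\end{proof}

\section{Heat kernel estimates at bounded speed}

We are now in a position to prove Theorem \ref{bounded}. In this section the constants may depend on $\Lambda$.

\begin{proof}[Proof of Theorem \ref{bounded}]
By \eqref{conjugate} the statement is equivalent to
\begin{equation}\label{goal}
q_t(x,y)\asymp e^{-Qm}\varphi_t(d+1)\qquad\text{for } t\ge1,\ d\le\Lambda t .
\end{equation}

{\bf Lower bound.} Let $\ell=m+1/2$. Consider independent diffusions $Z,Z'$ starting from $x,y$, and let $T,T'$ be their hitting times of the level $\ell$. By \eqref{hunt} and Fatou's lemma, $q_t(x,y')\ge\E_x[q_{t-T}(Z_T,y');\,T<t]$ whenever $h(y')\le\ell$. Using this inequality twice, together with the symmetry of $q$, we obtain
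$$q_t(x,y)\ge\E\big[q_{t-T-T'}(Z_T,Z'_{T'});\ T+T'<t\big].$$
By Lemma \ref{top} and Proposition \ref{moment} there is a constant $R$ such that, conditionally on $(T,T')$, the event $d_\ell(Z_T,Z'_{T'})\le R$ has probability at least $1/4$. On this event, \eqref{conjugate} and compactness give $q_\tau(Z_T,Z'_{T'})\ge ce^{-Q\ell}$ for $1/4\le\tau\le1/2$. The sum $T+T'$ has density $\varphi(d+1)$, and therefore
$$q_t(x,y)\ge ce^{-Qm}\int_{t-1/2}^{t-1/4}\varphi_u(d+1)\,du\ge ce^{-Qm}\varphi_t(d+1).$$

{\bf Upper bound.} By symmetry we may assume $h(x)\ge h(y)$. By \eqref{bony} we have $q_t(x,y)\le Cq_{t+1}(xa_1,y)$. Replacing $(t,x)$ with $(t+1,xa_1)$ changes the right hand side of \eqref{goal} by a bounded factor, so we may assume $h(x)\ge h(y)+1$. Then
$$q_t(x,y)=\sum_{\ell=h(x),\,h(x)+1,\dots}\big(q^{\ell+1}_t(x,y)-q^\ell_t(x,y)\big).$$
Fix $\ell$ in this sum. Let $T$ be the hitting time of $\ell$ from $x$, and let $T'$ be an independent hitting time of $\ell+1$ from $y$. We apply \eqref{hunt}, Lemma \ref{killed}, the inequality $d_\ell(Z_T,y)\ge d_\ell(x,y)-d_\ell(x,Z_T)$ and Proposition \ref{moment}, in this order. The result is
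$$q^{\ell+1}_t(x,y)-q^\ell_t(x,y)\le Ce^{-Q\ell}e^{-\theta d_\ell(x,y)}\,\Pb(t+1<T+T'\le t+2).$$
Set $j=\ell-m$ and $j_-=\max(-j,0)$. The density of $T+T'$ is $\varphi(d+1+2j)$. Since $t\ge1$ and $d\le\Lambda t$, for $u\in[t+1,t+2]$ we have
$$\varphi_u(d+1+2j)\le C(1+|j|)\,e^{(\Lambda+1)j_-}\,\varphi_t(d+1).$$
By Lemma \ref{top}, $d_\ell(x,y)\ge ce^{-\alpha j}-1$. Hence
$$q_t(x,y)\le Ce^{-Qm}\varphi_t(d+1)\sum_j(1+|j|)\exp\big(-Qj+(\Lambda+1)j_--c\,e^{-\alpha j}\big).$$
Here $j$ runs over a subset of a translate of $\mathbb Z$, and the series is bounded independently of the translate.
\end{proof}

\section{The mean curvature of geodesic spheres}

From now on the metric is Riemannian and has nonpositive curvature. Thus $G$ is a Cartan--Hadamard manifold with bounded curvature, and $\nabla h=X_0$.

\subsection{Two invariant solutions of the Riccati equation}
Write $D=S+\Theta$, with $S$ symmetric and $\Theta$ skew-symmetric. Koszul's formula gives $\nabla_{X_0}X_0=0$ and, for $Y\in\lien$,
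\begin{equation}\label{connection}
\nabla_{X_0}Y=\Theta Y,\qquad\nabla_YX_0=-SY,\qquad R(Y,X_0)X_0=([\Theta,S]-S^2)Y.
\end{equation}

\begin{lemma}\label{riccati}
There exist left-invariant symmetric endomorphism fields $U_+$ and $U_-=S$ which vanish on $X_0$, are positive definite on $\lien$, have trace $Q$, and satisfy
\begin{equation}\label{ric}
\nabla_{\pm X_0}U_\pm+U_\pm^2+R(\cdot,X_0)X_0=0.
\end{equation}
\end{lemma}

\begin{proof}
On $\lien$ one has $\nabla_{X_0}U=[\Theta,U]$ for every left-invariant $U$ that preserves $\lien$. So for $U_-=S$, equation \eqref{ric} is the last identity in \eqref{connection}, and $\tr S=Q$.

Let $B$ be the inverse of the positive definite matrix $\int_0^\infty e^{-sD}e^{-sD^T}ds$. Then $BD+D^TB=B^2$. Set $U_+=B-S$. By \eqref{connection}, the left hand side of \eqref{ric} equals $B^2-BD-D^TB=0$. Moreover
$$U_++\Theta=B-D^T=BDB^{-1},$$
so $\tr U_+=Q$, and the eigenvalues of $U_+-\Theta=(U_++\Theta)^T$ have positive real part.

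It remains to prove positivity. Let $0\ne w\in\lien$. By \eqref{ric}, the fields whose left-invariant components are $e^{s(U_+-\Theta)}w$ and $e^{-sD}w$ are Jacobi fields along $s\mapsto a_s$. Their squared norms are positive, and they are convex because the curvature is nonpositive. The first tends to zero as $s\to-\infty$ and the second as $s\to+\infty$. Their derivatives at $s=0$ are therefore positive and negative, respectively. These derivatives are $2\langle U_+w,w\rangle$ and $-2\langle Sw,w\rangle$.
\end{proof}

After decreasing $\alpha$ we may assume that $U_\pm\ge\alpha$ on $\lien$.

\subsection{Estimates along a geodesic}
Let $o$ be the identity of $G$, and set
$$r=d(o,\cdot),\qquad b=r-h,\qquad\zeta=1-\langle\nabla r,\nabla h\rangle,\qquad\nu=\frac{n-1}2 .$$
The function $b$ is nonnegative and vanishes on the ray $\{a_s:s\ge0\}$. Writing $\p_r$ for the derivative along $\nabla r$, we have
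\begin{equation}\label{bformulas}
\p_rb=\zeta,\qquad|\nabla b|^2=2\zeta,\qquad\Delta b=\Delta r+Q.
\end{equation}

\begin{prop}\label{spheres}
At every point with $r\ge1$ one has
\begin{itemize}
\item[i)] $c\min(b,1)\le\zeta\le Cb$;
\item[ii)] $|\Delta r-Q|\le C\big(r^{-2}+\sqrt b\,(1+b)^{-2}\big)$.
\end{itemize}
In addition,
\begin{itemize}
\item[iii)] for $s\ge1$ and $\lambda>0$, the set $\mathcal V(s,\lambda)=\{w\in N:b(a_sw)\le\lambda\}$ is contained in $\{|w|\le C\sqrt\lambda\,e^{C\lambda}\}$ and has volume at most $C\lambda^\nu e^{Q\lambda/2}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\gamma:[0,r]\to G$ be the unit speed geodesic from $o$ to the given point $y$, and let $\zeta(u)=1-\langle\gamma',X_0\rangle\in[0,2]$. The component of $\gamma'$ in $\lien$ has squared norm $\zeta(2-\zeta)$. By \eqref{connection} we have $\zeta'=\langle S\gamma',\gamma'\rangle$, and so
\begin{equation}\label{zeta}
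\alpha\,\zeta(2-\zeta)\le\zeta'\le2\|S\|\,\zeta,\qquad b(y)=\int_0^r\zeta(u)\,du.
\end{equation}

i) The upper bound for $\zeta'$ gives $\zeta(u)\ge c\,\zeta(r)$ on $[r-1,r]$, hence $\zeta(r)\le Cb$. If $\zeta(r)\le1$, then $\zeta'\ge\alpha\zeta$ on $[0,r]$, hence $\alpha b\le\zeta(r)$.

ii) The Hessian $H$ of $r$ satisfies
$$\nabla_{\gamma'}H+H^2+R(\cdot,\gamma')\gamma'=0,\qquad H\ge0,\qquad H\gamma'=0,$$
and $|H|\le C$ for $u\ge1$. Fix a sign, and set $E=H-U_\pm$ and $\eta=|\gamma'\mp X_0|$. The tensors $\nabla U_\pm$ and $R$ are left-invariant and hence bounded. Subtracting \eqref{ric} we find
$$\nabla_{\gamma'}E+HE+EU_\pm=O(\eta).$$
We have $\tr(EHE)\ge0$ and $\tr(EU_\pm E)\ge\alpha(|E|^2-|EX_0|^2)$. For $u\ge1$ we also have $EX_0=H(X_0\mp\gamma')=O(\eta)$. It follows that
\begin{equation}\label{gronwall}
(|E|^2)'\le-\alpha|E|^2+C\eta^2\quad\text{and}\quad|E|\le C\qquad\text{on }[1,r].
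\end{equation}
Note that $\tr E(r)=\Delta r-Q$ for both signs.

If $b\le1/\alpha$ we use the upper sign. Then $\eta^2=2\zeta(u)\le2\zeta(r)\le Cb$, and \eqref{gronwall} gives $|E(r)|^2\le C(e^{-\alpha r}+b)$. This implies ii).

If $b>1/\alpha$, then $\zeta(r)>1$ and we use the lower sign. Let $u_0$ be the first time in $[1,r]$ at which $\zeta\ge1$. By \eqref{zeta} we have $b\le C+2(r-u_0)$, and $\eta^2=2(2-\zeta)\le2e^{-\alpha(u-u_0)}$ on $[u_0,r]$. Thus
$$|E(r)|^2\le C(1+r-u_0)e^{-\alpha(r-u_0)}\le Ce^{-\alpha b/4},$$
and ii) follows again.

iii) Let $y=a_sw$, so that $r\ge s\ge1$ and $|w|=d_s(o,y)$. By i) there is $b_0>0$ such that $b\le b_0$ implies $\zeta(r)\le1$. In that case $h$ is nondecreasing along $\gamma$ and $\zeta(u)\le\zeta(r)e^{-\alpha(r-u)}$. Projecting $\gamma$ to $\{h=s\}$ we obtain
$$|w|\le C\int_0^r\sqrt{2\zeta(u)}\,du\le C\sqrt b.$$
This proves iii) for $\lambda\le b_0$. In general $m(o,y)=s+b/2$, so $|\delta_{-b/2}w|\le C$ by Lemma \ref{top}. Hence $\mathcal V(s,\lambda)\subset\delta_{\lambda/2}(\{|w|\le C\})$. Since $\delta_{\lambda/2}$ multiplies volumes by $e^{Q\lambda/2}$, this and \eqref{contract} prove iii) for $\lambda>b_0$.
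\end{proof}

\section{Heat kernel estimates at large speed}

In this section we prove Theorem \ref{main}. By invariance we take $x=o$, and we regard $\Gamma=\Gamma_t(o,y)$ and $\Phi=\Phi(t,r(y))$ as functions of $(t,y)$. We write $v=r/t$.

The comparison theorem of Debiard, Gaveau and Mazet \cite{DGM} gives
\begin{equation}\label{euclid}
\Gamma\le(4\pi t)^{-n/2}e^{-r^2/4t}.
\end{equation}
By the theorem of Cheeger and Yau \cite{CY}, $\Gamma$ is bounded below by the heat kernel of a space of constant negative curvature. So the reverse of \eqref{euclid} holds, up to a constant, when $t\le1$ and $r$ is bounded. Together with Theorem \ref{bounded} this shows that for every $\Lambda\ge3$
\begin{equation}\label{known}
\Gamma\asymp\Phi\qquad\text{on }\{r\le3\}\cup\{v\le\Lambda\}.
\end{equation}
Observe also that on $\{r\ge1,\ v\ge1\}$ one has
$$\Phi\asymp F:=t^{-n/2}r^\nu e^{-Q^2t/4-Qr/2-r^2/4t}.$$

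\subsection{Barriers outside a thin tube}

\begin{lemma}\label{barrier}
There exists $\Lambda\ge3$ with the following property. Let
$$\Omega=\{(t,y):\ t>0,\ r>3,\ v>\Lambda,\ vb>\Lambda\}.$$
If $\Gamma/\Phi$ is bounded above on the complement of $\Omega$, then it is bounded above on $\Omega$. The same is true for positive lower bounds.
\end{lemma}

\begin{proof}
We have $\p_r\log F=-\tilde v/2$, where $\tilde v=v+Q-2\nu/r$. If $\Lambda$ is large, then $v/2\le\tilde v\le2v$ in $\Omega$. A direct computation gives
$$\mathcal E:=\frac{(\Delta-\p_t)F}F=\frac{\nu(\nu-1)}{r^2}-\frac{\tilde v}2(\Delta r-Q).$$
Let $\omega(b)=2\arctan\sqrt b$, so that $\omega'=b^{-1/2}(1+b)^{-1}$ and $|\omega''|\le2\omega'/b$. For a constant $A\ge1$ consider the bounded function
$$W=A\big(\omega(b)-r^{-1}\big),$$
which is smooth in $\Omega$. Then
\begin{equation}\label{supersol}
\frac{(\Delta-\p_t)(Fe^{\pm W})}{Fe^{\pm W}}=\mathcal E\pm\Delta W+|\nabla W|^2\mp\tilde v\,\p_rW .
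\end{equation}
By \eqref{bformulas}, $\p_rW=A\,\Xi$ with $\Xi=\omega'\zeta+r^{-2}$. Proposition \ref{spheres} i) gives $\omega'\zeta\ge c\sqrt b\,(1+b)^{-2}$, so by ii) we have
$$|\mathcal E|\le C_1v\,\Xi .$$
From \eqref{bformulas}, the bound $\zeta\le Cb$ and the boundedness of $\Delta r$ we get
$$|\Delta W|+|\nabla W|^2\le C_2A^2(\omega'+r^{-2}).$$
In $\Omega$ we also have $v\zeta\ge c\min(vb,v)\ge c\Lambda$, and therefore $v\,\Xi\ge c\Lambda(\omega'+r^{-2})$. The constants $C_1\ge1$, $C_2$ and $c$ do not depend on $A$ or $\Lambda$. We choose first $A=4C_1$, and then $\Lambda$ so large that $c\Lambda\ge4C_2A$. With these choices
$$\tilde v\,\p_rW\ge\tfrac12Av\,\Xi\ge|\mathcal E|+|\Delta W|+|\nabla W|^2.$$
By \eqref{supersol}, $Fe^W$ is a supersolution and $Fe^{-W}$ is a subsolution of the heat equation in $\Omega$. Both are comparable with $\Phi$ there.

On $\Omega\cap\{t\le t_0\}$ the functions $F$ and $\Gamma$ tend to zero uniformly as $t\to0$ or $r\to\infty$, by \eqref{euclid}. The conclusion follows from the weak maximum principle, applied to $\Gamma-CFe^W$ and to $cFe^{-W}-\Gamma$.
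\end{proof}

We fix this value of $\Lambda$. In view of \eqref{known} it remains to estimate $\Gamma$ on the tube
$$\mathcal T=\{(t,y):\ t>0,\ r\ge3,\ v\ge\Lambda,\ vb\le\Lambda\}.$$

\subsection{A Harnack inequality uniform in the speed}
Let $g_t(s)=(4\pi t)^{-1/2}e^{-s^2/4t}$ be the density of $\sigma_t$ under $\Pb_o$. For $w\in N$ define
$$J(t,s,w)=\frac{e^{Qs}\,q_t(o,a_sw)}{g_t(s)} .$$
Since $a_sw=\delta_s(w)a_s$, we have
\begin{equation}\label{mass}
\int_NJ(t,s,w)\,dw=1
\end{equation}
for almost every $s$. By \eqref{euclid} and Proposition \ref{spheres} iii) the integral converges locally uniformly in $s\ge1$, so \eqref{mass} holds for every $s\ge1$. At $y=a_sw$ one has $r=s+b$, and \eqref{conjugate} yields
\begin{equation}\label{JF}
J(t,s,w)=\sqrt{4\pi}\;\frac\Gamma F\;v^\nu\exp\Big(-\frac{Qb}2-\frac{b(2s+b)}{4t}\Big).
\end{equation}

\begin{lemma}\label{moving}
For every $R\ge1$ there exists $C_R>0$ such that, if $s\ge1$, $V=s/t\ge1$ and $|w|,|w'|\le RV^{-1/2}$, then
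$$C_R^{-1}J\Big(t-\frac1{2V},\,s-\frac12,\,w'\Big)\le J(t,s,w)\le C_R\,J\Big(t+\frac1{2V},\,s+\frac12,\,w'\Big).$$
\end{lemma}

\begin{proof}
Let $Y$ be the right-invariant vector field that agrees with $X_0$ at $o$. Its flow is the left translation by $a_\tau$, which commutes with $L$, and $Yh=X_0h=1$. It follows that the function
$$u(\tau,y)=e^{Vh(y)/2+V^2\tau/4}\,q_{t+\tau}(o,a_{s+V\tau}\,y),\qquad\tau>-t,$$
is a positive solution of
$$\p_\tau u=Lu+V(Y-X_0)u .$$
The field $Y-X_0$ is smooth and vanishes at $o$. Let $\xi$ be Riemannian normal coordinates centered at $o$, and set $\xi=V^{-1/2}\xi'$ and $\tau=\tau'/V$. Since $t\ge1/V$, the rescaled equation holds in the cylinder $\{|\tau'|<1,\ |\xi'|<2R\}$. There it has no zero order term, and its ellipticity constants and the bounds on its coefficients are independent of $V\ge1$. The parabolic Harnack inequality \cite{KS} gives
$$C^{-1}u\Big(-\frac1{2V},w'\Big)\le u(0,w)\le C\,u\Big(\frac1{2V},w'\Big),$$
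where we have used $d(o,w)\le|w|$. On the other hand, since $s+V\tau=V(t+\tau)$,
$$u(\tau,w)=e^{-Qs}g_t(s)\;e^{-QV\tau}(1+\tau/t)^{-1/2}\,J(t+\tau,s+V\tau,w).$$
For $|\tau|\le1/(2V)$ the factor $e^{-QV\tau}(1+\tau/t)^{-1/2}$ lies between two positive constants, and the lemma follows.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(t,y)\in\mathcal T$ and write $y=a_sw$. Then $b\le1$, $s\ge2$, and $V=s/t$ satisfies $2\le2v/3\le V\le v$. The exponential factor in \eqref{JF} is comparable with $1$, so at this point
\begin{equation}\label{tube}
\Gamma/\Phi\asymp V^{-\nu}J(t,s,w).
\end{equation}
By Proposition \ref{spheres} iii) we also have $|w|\le CV^{-1/2}$.

{\bf Upper bound.} We integrate the second inequality of Lemma \ref{moving} over the ball $\{|w'|\le V^{-1/2}\}$, whose volume is at least $cV^{-\nu}$. By \eqref{mass} we obtain $J(t,s,w)\le CV^\nu$. Hence $\Gamma\le C\Phi$ on $\mathcal T$. By \eqref{known} and Lemma \ref{barrier}, this bound holds for all $t$ and $y$.

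{\bf Lower bound.} Let $t'=t-1/(2V)$ and $s'=s-1/2$, so that $s'/t'=V$ and $s'\ge1$. For $w'\in N$ let $b'=b(a_{s'}w')$. The speed at $(t',a_{s'}w')$ lies between $V$ and $V(1+b')$. The global upper bound just proved and \eqref{JF} therefore give
$$J(t',s',w')\le CV^\nu(1+b')^\nu e^{-Qb'/2-Vb'/2}.$$
We integrate over the sets $\{j<Vb'\le j+1\}$ and use Proposition \ref{spheres} iii). Since $V\ge1$, for every integer $j_0\ge1$ we find
$$\int_{N\setminus\mathcal V(s',\,j_0/V)}J(t',s',w')\,dw'\le C\sum_{j\ge j_0}(j+2)^{2\nu}e^{-j/2}.$$
Fix $j_0$, independently of $(t,y)$, so that the right hand side is at most $1/2$. By \eqref{mass} the integral of $J(t',s',\cdot)$ over $\mathcal V(s',j_0/V)$ is at least $1/2$. This set has volume at most $CV^{-\nu}$ and lies in a ball $\{|w'|\le CV^{-1/2}\}$. It thus contains a point $w'$ with $J(t',s',w')\ge cV^\nu$.

The first inequality of Lemma \ref{moving} now gives $J(t,s,w)\ge cV^\nu$. By \eqref{tube} we have $\Gamma\ge c\,\Phi$ on $\mathcal T$, and by \eqref{known} and Lemma \ref{barrier} this holds everywhere.
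\end{proof}

\begin{rmrk}
The curvature hypothesis is used only for small times and large speeds. We make no claim about these regimes for a general left-invariant metric, where conjugate points can alter the power of $t$; see the discussion in \cite{CH}.
\end{rmrk}

\section{Application I: Green functions, uniformly in the spectral parameter}

For $\kappa\ge0$ the Green function of $-\Delta-Q^2/4+\kappa^2$ is
$$\mathcal G_\kappa(x,y)=\int_0^\infty e^{(Q^2/4-\kappa^2)t}\,\Gamma_t(x,y)\,dt.$$
Estimates for a fixed value of the parameter are the subject of \cite{Da}, \cite{DHU} and \cite{Ur}. Theorem \ref{main} gives constants that do not depend on it.

\begin{cor}\label{green}
Under the hypotheses of Theorem \ref{main}, uniformly for $\kappa\ge0$ and $d=d(x,y)\ge1$,
$$\mathcal G_\kappa(x,y)\asymp(1+\kappa)^{\frac{n-3}2}\,e^{-(Q/2+\kappa)d}.$$
\end{cor}

\begin{proof}
Let $T$ be a random variable with density $e^{\kappa d-\kappa^2t}\varphi_t(d)$. By Theorem \ref{main},
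$$\mathcal G_\kappa\asymp e^{-(Q/2+\kappa)d}\;\E(1+d/T)^{\frac{n-3}2}.$$
Differentiating the Laplace transform of $\varphi(d)/d$ with respect to $d$ we get
$$\E\,T^{-j}=d\,e^{\kappa d}\Big(-\frac2d\,\frac{\p}{\p d}\Big)^j\frac{e^{-\kappa d}}d .$$
Thus $\E(d/T)=2\kappa+2/d$ and $\E(d/T)^j\le C_j(1+\kappa)^j$. The variable $(1+d/T)/(1+\kappa)$ has mean at least $1$, and each of its positive moments is bounded independently of $\kappa$ and $d$. By H\"older's inequality each positive moment is then comparable with $1$. This settles the case $n\ge3$.

For $n=2$ the lower bound follows from Jensen's inequality. For the upper bound we use $\E T=d/(2\kappa)$, which gives $\E(1+d/T)^{-1/2}\le\min(1,(2\kappa)^{-1/2})$.
\end{proof}

\section{Application II: The Sobolev inequality at the bottom of the spectrum}

By \eqref{conjugate} and Theorem \ref{bounded}, the bottom of the spectrum of $-\Delta$ is $Q^2/4$. The following inequality is known in hyperbolic space \cite{MS} and in other symmetric spaces \cite{BP}, where it can be derived from the Kunze--Stein phenomenon. Here the lower bound for the heat kernel takes the place of that phenomenon.

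\begin{cor}
Under the hypotheses of Theorem \ref{main}, if $n\ge3$ and $2<p\le2n/(n-2)$, there exists $c_p>0$ such that
$$\int_G|\nabla f|^2d\mu-\frac{Q^2}4\int_Gf^2d\mu\ge c_p\Big(\int_G|f|^pd\mu\Big)^{2/p}\qquad\text{for all }f\in C_0^\infty(G).$$
\end{cor}

\begin{proof}
Let $P=-\Delta-Q^2/4\ge0$. For $\kappa>0$ one has $\mathcal G_\kappa\le\mathcal G_0$ and
$$\|(P+\kappa^2)^{-1/2}\|_{2\to p}^2=\|(P+\kappa^2)^{-1}\|_{p'\to p}.$$
Letting $\kappa\to0$, we see that it is enough to show that the kernel $\mathcal G_0$ defines a bounded operator from $L^{p'}$ to $L^p$.

On $\{d<1\}$, Theorem \ref{main} shows that $\mathcal G_0$ and the kernel of $(1-\Delta)^{-1}$ are both comparable with $d^{2-n}$. The latter operator is bounded from $L^{p'}$ to $L^p$, by the Sobolev embedding on manifolds of bounded geometry.

For $j\ge1$ let $M_j$ be the operator whose kernel is the indicator function of $\{j\le d<j+1\}$. On this set, Theorem \ref{main} with $t=j^2$ gives $e^{Q^2t/4}\Gamma_t\ge cj^{-2}e^{-Qj/2}$. Since $e^{-tP}$ is a contraction of $L^2$, it follows that $\|M_j\|_{2\to2}\le Cj^2e^{Qj/2}$. Clearly $\|M_j\|_{1\to\infty}\le1$, so by interpolation $\|M_j\|_{p'\to p}\le Cj^2e^{Qj/p}$. By Corollary \ref{green} the part of $\mathcal G_0$ on $\{d\ge1\}$ has norm at most $C\sum_jj^2e^{-Qj/2+Qj/p}$, which is finite because $p>2$.
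\end{proof}

\end{document}
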